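\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\sigma}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Renormalization group pathologies at the critical point of
  some Ising ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The standard block spin transformations can map a low temperature Ising
measure to a measure that is not Gibbsian. It has been expected that these
pathologies stay away from critical points. We prove that they do not.
For the nearest neighbor model on the square lattice with sufficiently
anisotropic couplings, two by two majority rule maps the critical measure to
a non-Gibbsian measure. The map is undefined on a whole neighborhood of the
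critical point in a Banach space of interactions. The result extends to every
dimension $d\ge2$, to majority rule with any even block size, and to the
Kadanoff and block averaging transformations with any block size. Majority
rule with an odd block size fails at the critical point of a planar
ferromagnet with a second neighbor coupling.
\end{abstract}

\section{Introduction}

The ferromagnetic nearest neighbor Ising model on the square lattice has the
Hamiltonian
\begin{equation}
H=-\gamma\sum_x \s_x\s_{x+e_1}-\epsilon\sum_x\s_x\s_{x+e_2},
\label{ham}
\end{equation}
where the inverse temperature has been absorbed into $\gamma,\epsilon>0$.
It is critical on Onsager's curve $\sinh 2\gamma\,\sinh 2\epsilon=1$
\cite{onsager}. The majority rule transformation divides the lattice into two
by two blocks and gives each block the sign of the sum of its spins, with ties
decided by a fair coin. The renormalization group (RG) picture of the critical
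point assumes that the block spins are again governed by a Hamiltonian. We
will prove that this is false at every point of Onsager's curve with $\gamma$
sufficiently large.

Griffiths and Pearce \cite{gp} and Israel \cite{israel} were the first to
argue that a renormalized Hamiltonian need not exist. Van Enter, Fern\'andez
and Sokal \cite{efs} proved that at low temperatures decimation, Kadanoff
transformations, block averaging and some majority rules produce measures that
are not Gibbsian. Van Enter and Le Ny \cite{eln} proved this for decimation of
the one-dimensional Dyson model. Van Enter, Fern\'andez and Koteck\'y
\cite{efk} found pathologies for majority rule in a strong field, and for
decimated Potts models above the transition temperature. The result closest to
ours is due to van Enter \cite{ve}. He constructed special block spin
transformations that are ill-defined at arbitrarily high temperatures, and
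obtained from them the first pathology at a critical point.

For the transformations in common use, the results near critical points have
suggested the opposite conclusion. Kennedy \cite{k93} gave evidence that
majority rule is defined at the critical point of the isotropic planar model.
There is numerical evidence for majority rule in \cite{co} and for block
averaging in \cite{bmo}. Haller and Kennedy \cite{hk} proved that the first
step of the RG is defined near the critical temperature in two examples, a
decimation and a Kadanoff transformation. Kennedy \cite{k20} proved the same
for decimation and majority rule in Dyson chains with a large nearest neighbor
coupling $\gamma$ and a small long range coupling $\epsilon$. Whether RG maps
are defined at second order transitions is still listed as an open question
in \cite{arz}.

These works all study the \emph{constrained system}, which is the system of
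original spins with the block spins held fixed. A pathology can occur when the
constrained system has a phase transition. The reason for optimism at a
critical point is that fixing the block spins usually lowers the transition
temperature. We work in the same regime as \cite{k20}, with one large coupling
and the others small. There each block lies along a single strongly coupled
chain. Here each block meets several chains, and the constraint can then raise
the transition temperature.

We first describe the mechanism heuristically. Think of $e_1$ as vertical.
For large $\gamma$ each vertical line is an Ising chain with correlation
length of order $e^{2\gamma}$. The chains order when $\epsilon e^{2\gamma}$ is
of order one, and indeed $\tanh\epsilon=e^{-2\gamma}$ on Onsager's curve. Now
let the block spins alternate in the vertical direction. A column of blocks
contains two chains, and these cannot have the same sign throughout two
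consecutive blocks. So nearly every block is a tie, and the column is in one
of the states $(+,-)$ and $(-,+)$. To change state, both chains must flip at
almost the same height. The correlation length of the column is therefore of
order $e^{4\gamma}$. Adjacent columns still interact with strength $\epsilon$,
so the constrained system orders when $\epsilon e^{4\gamma}$ is large. At the
critical point this quantity is about $e^{2\gamma}$.

The ordered states are the stripe pattern $(+-)(-+)(+-)\cdots$ and its
translate by one block. This order can be detected with block spins. A column
whose block spins are all $+$ attracts $+$ chains on both sides. The stripes
fit between two such columns if the number of columns between them is even,
and do not fit if it is odd. So the two columns interact with an energy per
unit length that does not decay with their distance. No summable Hamiltonian
for the block spins can produce such an interaction.

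The goal of this paper is to prove this for a general class of kernels
(Theorem~\ref{general}). For blocks of side $b\ge2$, we obtain an open set of
interactions which contains critical points and on which the RG map is
undefined, in each of the following cases (Theorems~\ref{soft} and
\ref{majority}).
\begin{enumerate}
\item Majority rule with $b$ even, for nearest neighbor models in any
dimension $d\ge2$.
\item Block averaging and all Kadanoff transformations, for any $b$ and
nearest neighbor models in any dimension $d\ge2$. The same holds for an open
dense subset of the monotone, reflection symmetric kernels.
\item Majority rule with $b$ odd, for a planar ferromagnet whose large
coupling joins second neighbors.
\end{enumerate}
For \eqref{ham} with two by two majority rule and $\gamma/\epsilon$ large, the
pathology extends up to nearly twice the critical temperature. To our
knowledge these are the first pathologies at a critical point for any of the
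standard transformations. They show that none of these transformations is
defined on the whole critical surface of the Ising ferromagnets.

In all of our results the kernel is fixed first and $\gamma$ is then taken
large. We prove nothing about the isotropic model, or about decimation. The
idea that a constrained system may order before the original one is already
used in \cite{efk,ve}, and striped states made of ties appear in the treatment
of block averaging in \cite{efs}. Our Peierls argument uses Dobrushin's device
of translating the interior of a contour \cite{dob}.

\section{Proof that the first step of RG is not defined}

We work on $\Z^d$, $d\ge2$, with the Hamiltonian
\begin{equation}
H=-\gamma\sum_x\s_x\s_{x+qe_1}
-\epsilon\sum_x\sum_{i=1}^d a_i\,\s_x\s_{x+e_i}+\sum_X\Phi_X(\s).
\label{main}
\end{equation}
Here $a_2=1$ and $a_3,\dots,a_d>0$. Either $q=1$ and $a_1=0$, which is the
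nearest neighbor model, or $q=2$ and $a_1=1$. The perturbation $\Phi$ is any
translation invariant interaction, indexed by finite nearest neighbor
connected sets $X$, for which
\[
\|\Phi\|=\sum_{X\ni0}\sup_\s|\Phi_X(\s)|
\]
is finite. Every finite range interaction, including a magnetic field, can be
written in this form.

The blocks are $B_y=by+\{0,\dots,b-1\}^d$, with $b\ge2$. The block spin $s_y$
takes values in a finite set. The kernel $k(\s_{B_y};s_y)\ge0$ sums to one
over $s_y$, and we assume that $k(\,\cdot\,;s)$ is not identically zero for
any value $s$. If $\mu$ is a Gibbs measure for \eqref{main}, the renormalized
measure $\nu$ is given on finite sets $Y$ by
\[
\nu(s_Y)=\int\prod_{y\in Y}k(\s_{B_y};s_y)\,d\mu(\s).
\]
Every configuration in a block has $\mu$-probability bounded below, given the
spins outside the block. Hence the $\nu$-probability of each value of $s_y$,
given any other block spins, is bounded below. In particular $\nu$ has full
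support.

Let $T_y$ be the translation that takes $y$ to the origin. We will disprove
the following property.
\begin{itemize}
\item[(Q)] There is a function $p(r\,|\,s)$, continuous in $s$ for the product
topology, such that for every $y$ the conditional probability that $s_y=r$,
given all the other block spins, is $p(r\,|\,T_ys)$ almost surely.
\end{itemize}
Property (Q) holds if $\nu$ is a Gibbs measure for a translation invariant,
absolutely summable interaction. When $\mu$ is translation invariant, it holds
whenever $\nu$ is quasilocal \cite{efs}. We say that the RG map is \emph{not
defined} at $H$ if (Q) fails for every Gibbs measure $\mu$ of $H$.

We keep the kernel general for now, and need some notation to state our
hypotheses on it. The bonds in the first sum of \eqref{main} are
\emph{strong}, and those in the second sum with $a_i>0$ are \emph{weak}. A
bond is \emph{broken} if its two spins differ. A broken strong bond is a
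\emph{kink}. A \emph{chain} is a set $x+q\Z e_1$. A \emph{column} is the union
of the blocks with given $y_2,\dots,y_d$. Its left and right \emph{faces} are
its sites with the smallest and the largest $x_2$. A configuration in a column
with no kinks is specified by one spin for each chain. We denote such
configurations by $\xi$.

Fix a sequence $\pi_m$ of block spin values with period $P$, where $q$ divides
$Pb$. Our background block spin configuration is $s_y=\pi_{y_1}$. Divide each
column into \emph{slices} of $P$ consecutive blocks, $jP\le y_1<(j+1)P$. A
vertical bond belongs to the slice containing its upper end. For a slice, let
\[
w=\prod_y k(\s_{B_y};\pi_{y_1}),
\]
where the product is over its blocks. Let $E$ be the sum of the $a_i$ over its
broken weak bonds, not counting bonds between different columns. For a
configuration $\xi$ the values $w(\xi)$ and $E(\xi)$ are the same in every
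slice. Let $w_*=\max_\xi w(\xi)$, and let $G$ be the set of $\xi$ that attain
this maximum. We assume the following.
\begin{itemize}
\item[(H1)] $w_*>0$, and any two distinct elements of $G$ differ on at least
two chains.
\item[(H2)] The minimum of $E$ on $G$ is attained at exactly two
configurations $\xi^+,\xi^-$. They do not depend on $x_3,\dots,x_d$, and
$\xi^\pm$ equals $\pm1$ on the left face and $\mp1$ on the right face.
\item[(H3)] There is a block spin value $\star$ for which
$k(\,\cdot\,;\star)$ is a nondecreasing, nonconstant function of the spins.
\end{itemize}
Some kernels have a further property, which will give a larger region.
\begin{itemize}
\item[(H4)] The product of $k(\xi;\star)$ over the blocks of a slice is
maximal only when $\xi$ is identically $+1$.
\end{itemize}

The parameters will satisfy
\begin{equation}
0<\epsilon\le\delta,\qquad e^{-4\gamma}\le\delta\epsilon,\qquad
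\|\Phi\|\le\delta\epsilon
\label{region}
\end{equation}
for a small $\delta$. Note that this implies $e^{-2\gamma}\le\delta$. If (H4)
does not hold we also fix $\kappa>1$ and require
\begin{equation}
\kappa^{-1}\le\epsilon e^{2\gamma}\le\kappa .
\label{window}
\end{equation}
The letters $c,C$ denote positive constants that depend only on
$d,b,q,a_i,k,\pi$ and $\kappa$. We will choose a large number $\lambda$ in
terms of these constants, and then choose $\delta\le1/\lambda$ small in terms
of $\lambda$.

Let $L=\lceil\lambda/\epsilon\rceil$, so that
$\lambda\le\epsilon L\le2\lambda$. Group the slices of each column into
\emph{cells} of $L$ consecutive slices. The cells form a copy of $\Z^d$. For a
slice with $j$ kinks put
\[
u=e^{-2\gamma j}\,w/w_* ,
\]
and let $u_t$ be the product of $u$ over the slices in the cell $t$. A slice
is \emph{quiet} if it has no kinks and the values of its chains form an
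element of $G$. A cell is quiet if all of its slices are. In that case
$u_t=1$. The first lemma says that a column is quiet nearly everywhere. It
uses only (H1).

\begin{lemma}\label{column}
Fix $\lambda,\zeta\ge1$ and let $\delta$ be sufficiently small. Take $n$
consecutive cells in a column, and fix the spins just below them to agree with
an element of $G$. Let $N$ be the number of these cells that are not quiet.
Then
\[
\sum_\s\zeta^N\prod_t u_t\le2^n,
\]
where the sum is over all configurations in the $n$ cells.
\end{lemma}

\begin{proof}
Call a maximal run of slices that are not quiet an excursion. The chains enter
an excursion with values in $G$, so its first slice contains a kink. If it is
followed by a quiet slice, the chains also leave it with values in $G$. By
(H1) it then contains at least two kinks.

An excursion of $l$ slices meets at most $2+l/L$ cells. So we may replace
$\zeta^N$ by a factor $\zeta^2$ for each excursion and a factor $\zeta^{1/L}$
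for each slice in an excursion. There is a constant $\theta<1$ such that
$u\le\theta$ for any slice that has no kinks and is not quiet. For small
$\delta$ we have $\zeta^{1/L}\le2$ and $\theta\zeta^{1/L}\le(1+\theta)/2$.

Cut an excursion into pieces, each consisting of one slice with kinks and the
slices without kinks that follow it. Given the entering values, a piece is
determined by its length and the positions of its kinks. So the pieces with
$j$ kinks have total weight at most $(Ce^{-2\gamma})^j$. There are at most
$2^j$ ways to divide $j$ kinks among consecutive pieces. Hence the excursions
that begin at a given slice and end below the top have total weight at most
$C\zeta^2e^{-4\gamma}$. The excursions that reach the top, summed over their
length, have total weight at most $C\zeta^2e^{-2\gamma}$. Both bounds are
uniform in the entering values. The sum in the lemma is therefore at most
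\[
(1+C\zeta^2e^{-4\gamma})^{nL}\,(1+C\zeta^2e^{-2\gamma}).
\]
By \eqref{region}, $Le^{-4\gamma}\le2\lambda\delta$ and
$e^{-2\gamma}\le\delta$. The lemma follows.
\end{proof}

A \emph{wall} is a box of cells, with one cell in direction $2$ and $M$ cells
in each other direction, in which every block spin equals $\star$. Let $\eta$
denote the spins adjacent to its left and right faces, and let $n(\eta)$ be
the number of these that equal $-1$. Let $Z_w(\eta)$ be the sum over the spins
in the wall of the Boltzmann weight times the kernel. In $Z_w$ we omit $\Phi$,
include the bonds to $\eta$, and leave the other sides free. We show that a
wall acts on its neighbors like a positive field.

\begin{lemma}\label{wall}
There is a constant $c_0>0$, independent of $\lambda$, such that for
sufficiently small $\delta$ and sufficiently large $M$,
\[
Z_w(\eta)\le4^{M^{d-1}}e^{-c_0\epsilon\,n(\eta)}\,Z_w(+)
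\quad\text{for all }\eta .
\]
\end{lemma}

\begin{proof}
Suppose first that (H4) holds. Putting plus spins below the wall changes
$\log Z_w$ by at most $C\gamma M^{d-2}$. For large $M$ this changes
$Z_w(\eta)/Z_w(+)$ by a factor of at most $2^{M^{d-1}}$. We use Lemma
\ref{column} with $\pi_m\equiv\star$, for which $G$ contains only the plus
configuration. Divide $Z_w(\eta)$ by the all plus term of $Z_w(+)$. Each term
becomes $\prod_tu_t$ times a factor $e^{-2\epsilon a_i}$ for each broken weak
bond. A minus spin of $\eta$ next to a quiet cell gives a broken bond, and at
most $CL$ spins of $\eta$ are next to any one cell. So each term is at most
$e^{-2\epsilon n(\eta)}\zeta^N\prod_tu_t$ with $\zeta=e^{C\lambda}$. The wall
has $M^{d-1}$ cells, so Lemma \ref{column} gives the bound with $c_0=2$.

Now suppose that \eqref{window} holds. Let $\langle\,\cdot\,\rangle_h$ be the
Ising measure in the wall without the kernel, with fields $|h_x|\le\epsilon$
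on the faces. Let $Z_0(h)$ be its partition function, and let
$A=\prod_yk(\s_{B_y};\star)$. Then $Z_w(\eta)=Z_0(h)\langle A\rangle_h$, where
$h$ is $\epsilon$ times the adjacent spin of $\eta$. Expanding the
exponentials shows that $Z_0(h)\le Z_0(|h|)$. So it suffices to prove that
\begin{equation}
D(x):=\frac{\langle\s_xA\rangle_h}{\langle A\rangle_h}-\langle\s_x\rangle_h
\ge c
\label{Dbound}
\end{equation}
for all $x$ and $h$, since $D(x)$ is the derivative of
$\log\langle A\rangle_h$ with respect to $h_x$. We do this in three steps.

\emph{Step 1.} Consider a single finite chain with free ends, coupling
$\gamma$, and arbitrary fields bounded by $Ce^{-2\gamma}$. Let $I$ be an
interval of length at most $Ce^{2\gamma}$. We claim that
\begin{equation}
\Pr(\s\equiv1\text{ on }I)\ge c,\qquad \Pr(\s\equiv-1\text{ on }I)\ge c,
\qquad \mathrm{Cov}(\s_x,\s_{x'})\ge c
\label{chain}
\end{equation}
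for all $x,x'\in I$. For the first two bounds, condition on the spins at
distance more than $e^{2\gamma}$ from $I$. The fields on the remaining sites
change probabilities by a bounded factor. Without them the spins form a Markov
chain that flips with probability $(1+e^{2\gamma})^{-1}$ at each step. With
probability at least $c$, this chain goes from any given value to any other in
about $e^{2\gamma}$ steps, and with probability at least $c$ it is constant
across $I$. This proves the two bounds.

For the covariance take two independent copies $\s,\s'$. Given $\s+\s'$, the
variables $(\s-\s')/2$ form a zero field Ising chain with coupling $2\gamma$
on the set where the copies disagree. If $x$ and $x'$ are $l$ steps apart,
this gives
\[
\mathrm{Cov}(\s_x,\s_{x'})
=2(\tanh2\gamma)^{l}\,\Pr(\s\ne\s'\text{ at every site from $x$ to $x'$}).
\]
This is at least $c$, and \eqref{chain} is proved. The formula also shows that
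all covariances in the chain are nonnegative. By \eqref{window}, these facts
apply to any chain of the wall, conditioned on the other chains.

\emph{Step 2.} Since $A$ is nondecreasing, the FKG inequality \cite{fkg} and
Holley's coupling \cite{holley} give a pair $\s\ge\s'$, where $\s'$ has the
law $\langle\,\cdot\,\rangle_h$ and $\s$ has this law reweighted by $A$. Thus
$D(x)=\mathbb{E}(\s_x-\s'_x)\ge0$. Let $U$ be a set of
$m=\lceil e^{2\gamma}\rceil$ consecutive blocks in one column of the wall.
Every site of the wall lies in such a set. By \eqref{chain} and FKG,
$\s'\equiv-1$ on $U$ with probability at least $c$.

On the other hand, let $\theta_1=k(-;\star)/k(+;\star)$, where $\pm$ denotes a
constant block. By (H3), $\theta_1<1$. Without the kernel, and given the spins
outside $U$, the all plus configuration in $U$ has probability at least
$e^{-C\gamma}$. This is because only boundedly many strong bonds leave $U$,
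and the weak bonds and fields meeting $U$ have bounded total strength.
Comparing with this configuration, the probability that $\s$ is identically
$-1$ on half or more of the blocks of $U$ is at most
$e^{C\gamma}\theta_1^{m/2}$. This tends to zero as $\gamma\to\infty$. So with
probability at least $c$ the configurations $\s,\s'$ differ at $m/2$ or more
sites of $U$. Hence some chain $\cC'$ of the column satisfies
\begin{equation}
\sum_{x'\in\cC'\cap U}D(x')\ge cm .
\label{average}
\end{equation}

\emph{Step 3.} Let $\cC$ be a chain in the same column that is joined to
$\cC'$ by weak bonds, and let $x\in\cC\cap U$. Let $F$ be the conditional
expectation of $\s_x$ in $\langle\,\cdot\,\rangle_h$, given the spins off
$\cC$. By FKG on the chain $\cC$, reweighting by $A$ can only increase this
conditional expectation. Thus $D(x)\ge\mathbb{E}[F(\s)-F(\s')]$. Now $F$ is a
function of the fields acting on $\cC$, and its partial derivatives are
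covariances. They are all nonnegative, and are at least $c$ on $\cC\cap U$.
Every site of $\cC'\cap U$ has a weak bond to a site of $\cC\cap U$. Therefore
\[
D(x)\ge c\epsilon\sum_{x'\in\cC'\cap U}D(x')\ge c\epsilon m\ge c .
\]
In particular \eqref{average} holds for $\cC$, with a smaller constant. The
column has a bounded number of chains, at least two, and they are connected by
weak bonds. Repeating the argument proves \eqref{Dbound} on all of $U$.
\end{proof}

Next we consider the region between two walls. The \emph{strip} $\Lambda_R$ is
a box of cells, with $R$ cells in direction $2$ and $M$ cells in each other
direction, which carries the background block spins $\pi_{y_1}$. Number the
positions in direction $2$ by $1,\dots,R$. For $\tau=\pm$, the \emph{ground
state} $\tau$ equals $\xi^\tau$ in the columns at odd positions and
$\xi^{-\tau}$ in the columns at even positions. Translation by one cell in
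direction $2$ exchanges the two ground states. If $R$ is even, the ground
state $+$ is plus on both outer faces of the strip. If $R$ is odd, each ground
state is minus on one of the two outer faces. We put the ground state $+$
below the strip and leave the other sides free.

For a cell $t$, let $W_t$ be the sum of $2\epsilon(E-E(\xi^+))$ over its
slices. For horizontal nearest neighbor cells $t,t'$, let $W_{tt'}$ be the sum
of $2\epsilon a_i$ over the broken bonds between them. The Boltzmann weight
times the kernel is then $\cN_R\,v(\s)$, where
\begin{equation}
v(\s)=\prod_tu_te^{-W_t}\prod_{\{t,t'\}}e^{-W_{tt'}}\;
\exp\Bigl(-\sum_{X\subset\Lambda_R}\Phi_X(\s)\Bigr).
\label{weight}
\end{equation}
The constant $\log\cN_R$ is an affine function of $R$, because the numbers of
slices and of bonds of each kind are. Let $n(\s)$ be the number of minus spins
on the two outer faces, and define
\[
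Z_R=\sum_\s v(\s)\,e^{-c_0\epsilon\,n(\s)},\qquad
Z_R^+=\sum_{\s:\,n(\s)=0}v(\s).
\]

\begin{lemma}\label{strip}
If $\lambda$ is sufficiently large and $\delta$ is sufficiently small, then
for odd $R\ge5$, $M\ge R$ and $R'=R\pm1$,
\[
Z_R\le e^{-c\lambda M^{d-1}}\,Z^+_{R'} .
\]
\end{lemma}

\begin{proof}
A cell has \emph{type} $\tau$ if it is quiet and agrees with the ground state
$\tau$. Otherwise it has type $0$. By (H2) we have the following facts.
\begin{itemize}
\item A cell of type $\pm$ has $u_t=1$ and $W_t=0$. A quiet cell of type $0$
has $W_t\ge c\lambda$. Every cell has $W_t\ge-C\lambda$.
\item We always have $W_{tt'}\ge0$. It is zero if $t,t'$ have the same nonzero
type, and at least $c\lambda$ if they have the types $+$ and $-$.
\item Vertical neighbors cannot have the types $+$ and $-$, since the strong
bonds between them belong to the upper cell.
\end{itemize}
A \emph{defect} is a cell of type $0$, or a cell of type $\pm$ with a
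horizontal nearest neighbor of the opposite type.

\emph{The contour.} In the rest of the proof, two cells are adjacent if their
$\ell^\infty$ distance is one, and connectedness refers to this relation. The
boundary layer is the set of cells of $\Lambda_R$ within distance two of its
complement. It has at most $4dM^{d-1}$ cells. A cell of $\Lambda_R$ is
\emph{good} if it is not in the boundary layer, and it and all adjacent cells
have the same nonzero type. All other cells, including those outside
$\Lambda_R$, are bad. Let $\bar\Gamma$ be the infinite component of the set of
bad cells, and let $\Gamma=\bar\Gamma\cap\Lambda_R$. Then $\Gamma$ is
connected and contains the boundary layer.

Let $V$ be a component of the complement of $\bar\Gamma$. The cells of $V$
that are adjacent to $\Gamma$ are good. We claim that they all have the same
type, which we call $\tau(V)$. We use the argument of \cite{timar}. Mark each
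edge of the adjacency graph that joins a cell of type $+$ in $V$ to a cell
outside $V$. Adjacent good cells have the same type, so every triangle in the
graph has an even number of marked edges. Every closed path is a sum of
triangles modulo two, so it too has an even number. Both $V$ and its
complement are connected. If both types occurred, there would be a closed path
that leaves $V$ once by a marked edge and returns by an unmarked one. This
proves the claim.

It follows that every cell of $\Gamma$ adjacent to $V$ has type $\tau(V)$. In
particular two components with different labels $\tau(V)$ are at distance at
least three.

\emph{The cost of the contour.} Let $K$ be the number of defects in $\Gamma$.
A cell of $\Gamma$ outside the boundary layer is within distance one of a
defect. That defect is bad, and so belongs to $\Gamma$. Thus
$|\Gamma|\le4dM^{d-1}+3^dK$.

Now consider one of the $M^{d-1}$ lines of cells in direction $2$, and suppose
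that it contains no defect of $\Gamma$. Then consecutive cells of $\Gamma$ on
the line have the same nonzero type. Whenever the line crosses a component
$V$, the cells just before and after the crossing both have type $\tau(V)$. So
the two end cells of the line have the same nonzero type. Since $R$ is odd,
one of them is minus on its outer face, and this contributes at least $L$ to
$n(\s)$. Hence $K+n(\s)/L\ge M^{d-1}$. Together the two bounds give
\begin{equation}
\lambda K+\epsilon\,n(\s)\ge c\lambda|\Gamma| .
\label{cost}
\end{equation}

\emph{Removing the contour.} We define a configuration $\s'$ in
$\Lambda_{R'}$. In each component with $\tau(V)=+$ we keep $\s$. We translate
each component with $\tau(V)=-$, together with its spins, by $R'-R$ cells in
direction $2$. We fill all the remaining cells with the ground state $+$.
There are $|\Gamma|\pm M^{d-1}\le2|\Gamma|$ filled cells. After the
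translation, different components are still disjoint and not adjacent. No
component meets the first or last position of $\Lambda_{R'}$, and $R'$ is
even, so $n(\s')=0$.

In $\s'$ each component is surrounded by the same spins as in $\s$, up to the
translation. So the factors $u_t$, $e^{-W_t}$ and $e^{-W_{tt'}}$ that involve
a cell of a component are unchanged. The other such factors for $\s'$ equal
one. A connected set $X$ that does not meet $\Gamma$ lies in a single
component, and the same is true in $\Lambda_{R'}$ for a set that meets no
filled cell. So the last factor in \eqref{weight} changes by at most
$\exp(3|\Gamma|LPb^d\|\Phi\|)\le e^{C|\Gamma|}$, where we have used
$\delta\le1/\lambda$. Therefore
\[
v(\s)\le v(\s')\,e^{C|\Gamma|}\prod_{t\in\Gamma}u_te^{-W_t}
\prod_{\{t,t'\}\subset\Gamma}e^{-W_{tt'}}
\le v(\s')\,e^{C|\Gamma|}\,e^{-c\lambda K}\,\zeta^N\prod_{t\in\Gamma}u_t .
\]
Here $N$ is the number of cells of $\Gamma$ that are not quiet, and
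$\zeta=e^{C\lambda}$. By \eqref{cost},
\begin{equation}
v(\s)\,e^{-c_0\epsilon n(\s)}\le
v(\s')\,e^{(C-c\lambda)|\Gamma|}\,\zeta^N\prod_{t\in\Gamma}u_t .
\label{peierls}
\end{equation}

We can recover $\s$ from $\s'$, the set $\Gamma$, the labels $\tau(V)$, and
the spins in $\Gamma$. Fix $\Gamma$ and the labels. Then the spins just below
each maximal vertical run of cells of $\Gamma$ are determined, and agree with
an element of $G$. By Lemma \ref{column}, the sum of
$\zeta^N\prod_{t\in\Gamma}u_t$ over the spins in $\Gamma$ is at most
$2^{|\Gamma|}$. The sum of $v(\s')$ is at most $Z^+_{R'}$. There are at most
$3^d|\Gamma|$ components to label. Since $\Gamma$ is connected and contains a
fixed corner of the strip, there are at most $C^l$ choices of $\Gamma$ and the
labels with $|\Gamma|=l$. Summing \eqref{peierls} gives
\[
Z_R\le Z^+_{R'}\sum_{l\ge M^{d-1}}e^{(C-c\lambda)l}.
\]
For large $\lambda$ this proves the lemma.
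\end{proof}

Lemmas \ref{wall} and \ref{strip} show that the free energy of the constrained
system depends on the parity of the distance between walls, however far apart
they are. We now show that this contradicts (Q).

\begin{theorem}\label{general}
Assume (H1)--(H3) and let $\kappa>1$. There is a $\delta>0$ such that the RG
map is not defined at any Hamiltonian \eqref{main} that satisfies
\eqref{region} and \eqref{window}. If (H4) also holds, then \eqref{window} is
not needed.
\end{theorem}

\begin{proof}
Fix an odd $R\ge5$. We will let $M\to\infty$. We write $O(M^{d-1})$ for
quantities bounded by $M^{d-1}$ times a constant that may depend on everything
except $M$. Let $Y$ be the box of block sites with $0\le y_1<MLP$,
$0\le y_2\le2M(R+1)$, and $0\le y_i<M$ for $i\ge3$. Let $s^o$ equal $\star$ on
the planes $y_2=j(R+1)$, $j=0,\dots,2M$, and equal $\pi_{y_1}$ elsewhere. It
consists of $2M+1$ walls separated by strips of odd width $R$. Let $s^e$ be
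obtained by moving each wall with $j$ odd by one step in direction $2$. Its
strips have the even widths $R+1$ and $R-1$.

Let $Z(s)$ be the sum of the Boltzmann weight times the kernel over the spins
in the blocks of $Y$, with free boundary conditions. The interaction across
the boundary of this box is $O(M^{d-1})$. So for any Gibbs measure $\mu$,
\[
\log\frac{\nu(s^e_Y)}{\nu(s^o_Y)}=\log\frac{Z(s^e)}{Z(s^o)}+O(M^{d-1}).
\]
We add plus spins outside the first and last walls, and the ground state $+$
below each strip. This changes $\log Z(s)$ by $O(M^{d-1})$. We also drop the
terms $\Phi_X$ for which $X$ meets a wall. This changes $\log Z(s)$ by at most
$(2M+1)M^{d-1}LPb^d\|\Phi\|\le CM^d$. Each remaining $X$ lies in one strip.

For $s^o$ we sum over the spins in the walls and apply Lemma \ref{wall}. For
$s^e$ we keep only the configurations that are plus on the outer faces of all
the strips. For large $M$ we obtain
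\begin{align*}
Z(s^o)&\le e^{CM^d}\,Z_w(+)^{2M+1}\,(\cN_RZ_R)^{2M},\\
Z(s^e)&\ge e^{-CM^d}\,Z_w(+)^{2M+1}\,
(\cN_{R+1}Z^+_{R+1}\,\cN_{R-1}Z^+_{R-1})^M .
\end{align*}
We have $\cN_{R+1}\cN_{R-1}=\cN_R^2$. So Lemma \ref{strip} gives
\begin{equation}
\log\frac{\nu(s^e_Y)}{\nu(s^o_Y)}\ge(c\lambda-C)M^d\ge M^d
\label{parity}
\end{equation}
for large $M$, if $\lambda$ was chosen large enough. This choice does not
depend on $R$.

Suppose that (Q) holds. Since $\nu$ has full support, the continuous function
$p$ is bounded below. Let $\omega(l)$ be the largest change in
$\log p(r\,|\,s)$, over all $r$ and $s$, that can be produced by changing $s$
at $\ell^\infty$ distance more than $l$ from the origin. By uniform
continuity, $\omega(l)\to0$ as $l\to\infty$.

We pass from $s^o$ to $s^e$ by changing one block spin at a time. To move a
wall, we first change its block spins to the background values in some order.
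We then build the new wall in the reverse order. This pairs the change at $y$
with a change at $y+e_2$. The background is invariant under translation by
$e_2$, and the other walls are at distance at least $R$. So within distance
$R-1$, the second change is the translate of the inverse of the first.

A change at $y$ multiplies $\nu(s_Y)$ by a ratio of two conditional
probabilities $\nu(s_y=r\,|\,s_{Y\setminus\{y\}})$. Each of these is an
average of $p(r\,|\,T_ys)$ over the block spins outside $Y$. Suppose the cubes
of radius $R-1$ about $y$ and $y+e_2$ lie in $Y$. Then the two paired changes
in $\log\nu(s_Y)$ cancel up to $2\omega(R-1)$. There are $LPM^d$ pairs. Only
$O(M^{d-1})$ of them are too close to the boundary, and each of those
contributes a bounded amount. Thus
\[
\log\frac{\nu(s^e_Y)}{\nu(s^o_Y)}\le2\,\omega(R-1)\,LPM^d+O(M^{d-1}).
\]
Comparing with \eqref{parity} and letting $M\to\infty$, we find
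$\omega(R-1)\ge1/(2LP)$ for every odd $R\ge5$. This is a contradiction.
\end{proof}

For $\Phi=0$, let $\epsilon_c(\gamma)$ be the critical value of $\epsilon$. In
Section \ref{critical} we show that $\epsilon_c(\gamma)e^{2\gamma}$ is bounded
above and below for $\gamma\ge1$. So for a suitable $\kappa$, conditions
\eqref{region} and \eqref{window} hold whenever
\begin{equation}
\gamma\ge\gamma_0,\qquad
\tfrac12\epsilon_c(\gamma)\le\epsilon\le2\epsilon_c(\gamma),\qquad
\|\Phi\|\le\delta\epsilon,
\label{nbhd}
\end{equation}
if $\gamma_0$ is large. For each $\gamma\ge\gamma_0$ this includes a
neighborhood of the critical Hamiltonian. It remains to verify the hypotheses
for particular kernels.

\subsection{Block averaging and Kadanoff transformations}

For the nearest neighbor model there is a simple criterion for (H1) and (H2).
Take coordinates $0\le x_i<b$, $i\ge2$, in a column. Call $\xi$ a \emph{step}
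if it equals $+1$ for $x_2<r$ and $-1$ for $x_2\ge r$, where $1\le r\le b-1$.
Its mirror image is obtained by the reflection $x_2\mapsto b-1-x_2$.

\begin{lemma}\label{step}
Let $q=1$ and $a_i>b^{d-2}$ for $i\ge3$. Suppose that $w_*>0$, that $G$
contains a step and its mirror image, and that no two distinct elements of $G$
are comparable in the pointwise order. Then (H1) and (H2) hold.
\end{lemma}

\begin{proof}
Configurations that differ on only one chain are comparable, so (H1) holds.
A step and its mirror image have $E=Pb\cdot b^{d-2}$. A configuration that
depends on $x_i$ for some $i\ge3$ has $E\ge Pb\,a_i$, which is larger. The
constant configurations are comparable with the step, so they are not in $G$.
Hence the minimizers of $E$ on $G$ are the elements that depend only on $x_2$
and change sign exactly once. Any two steps are comparable, and so are their
mirror images. So there are exactly two minimizers, and they satisfy (H2).
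\end{proof}

Let $S$ be the sum of the spins in a block. Block averaging is the
transformation in which the block spin equals $S$. A kernel for block spins
$s=\pm1$ can be written as
\begin{equation}
k(\s;s)=\tfrac12\bigl(1+sf(\s)\bigr),\qquad|f|\le1 .
\label{f}
\end{equation}
The Kadanoff transformations have $f=\tanh(tS)$ with a parameter $t>0$. We
write $g(\xi)$ for the value of $f$ on the configuration $\xi$.

\begin{theorem}\label{soft}
Let $d\ge2$, $b\ge2$, $q=1$, and $a_i>b^{d-2}$ for $i\ge3$. Take either block
averaging, or a kernel \eqref{f} for which $f$ is nondecreasing and invariant
under $x_2\mapsto b-1-x_2$, and $g$ is strictly increasing. This includes
every Kadanoff transformation. Then there is a $\delta>0$ such that the RG map
is not defined anywhere in the region \eqref{region}. In particular it is not
defined at the critical point when $\gamma$ is large.
\end{theorem}

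\begin{proof}
Fix a step $\xi^+$. For block averaging let $\pi_m$ be constant, equal to the
value of $S$ on $\xi^+$. Then $G$ is the set of $\xi$ with this value of $S$,
and Lemma \ref{step} applies. Hypotheses (H3) and (H4) hold with $\star=b^d$.

For the kernel \eqref{f}, (H3) and (H4) hold with $\star=+1$. If a fraction
$\rho$ of the $\pi_m$ equal $+1$, then
\begin{equation}
w(\xi)=2^{-P}\bigl[(1+g(\xi))^\rho(1-g(\xi))^{1-\rho}\bigr]^P .
\label{w}
\end{equation}
As a function of $g\in[-1,1]$ this has its unique maximum at $g=2\rho-1$.
Since $g$ is strictly increasing, $|g(\xi^+)|<1$. Since $g$ takes only
finitely many values, we can choose a rational $\rho$ so close to
$(1+g(\xi^+))/2$ that $G=\{\xi:g(\xi)=g(\xi^+)\}$. This set contains the
mirror image of $\xi^+$, and no two of its elements are comparable. Now apply
Lemma \ref{step} and Theorem \ref{general}.
\end{proof}

The condition on $g$ is open. Any nondecreasing, reflection invariant $f$ is a
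limit of the functions $(1-t)f+tS/b^d$, $t\downarrow0$, which satisfy it. So
the theorem covers an open dense subset of the monotone, reflection symmetric
kernels. This remains true if we also require spin flip symmetry or the full
symmetry of the cube.

\subsection{Majority rule}

Majority rule is the kernel \eqref{f} with $f=\operatorname{sgn}S$, where
$\operatorname{sgn}0=0$.

\begin{theorem}\label{majority}
Consider majority rule in either of the following cases.
\begin{enumerate}
\item[(a)] $b$ is even, $d\ge2$, $q=1$, and $a_i>b^{d-2}$ for $i\ge3$.
\item[(b)] $b\ge3$ is odd, $d=2$, and $q=2$.
\end{enumerate}
There are $\gamma_0$ and $\delta>0$ such that the RG map is not defined
anywhere in the neighborhood \eqref{nbhd} of the critical points.

If $d=b=2$ and $q=1$, then for every $n\ge1$ there is a $\delta>0$ such that
the $n$-fold iterate of majority rule is not defined anywhere in the larger
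region \eqref{region}.
\end{theorem}

\begin{proof}
In cases (a) and (b) we take $\pi_m=(-1)^m$ and $\star=+1$. Then (H3) holds.
In case (a), \eqref{w} becomes $w=(1-g^2)/4$. So $G$ is the set of $\xi$ whose
spins sum to zero. It contains the step with $r=b/2$, and Lemma \ref{step}
applies.

In case (b), $\xi$ consists of a row $\xi_0$ of $b$ spins at the even heights
and a row $\xi_1$ at the odd heights. Let $\alpha$ and $\beta$ be their sums,
which are odd. In the blocks with $y_1$ even and odd we have, respectively,
\[
2S=b(\alpha+\beta)+(\alpha-\beta),\qquad
2S=b(\alpha+\beta)-(\alpha-\beta).
\]
So $w(\xi)=1$ if $b|\alpha+\beta|<\alpha-\beta$, and $w(\xi)=0$ otherwise.
Since $\alpha+\beta$ is even and $\alpha-\beta\le2b$, we find
\[
G=\{\xi:\alpha=-\beta>0\}.
\]
Flipping one chain changes $\alpha+\beta$, so (H1) holds.

Let $\Delta$ be the number of places where $\xi_0$ and $\xi_1$ differ, and let
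$J$ be the total number of sign changes in the two rows. Then
$E=b(2\Delta+J)$, and $\Delta\ge\alpha$ on $G$. If $\alpha\ge3$, then
$E\ge6b$. If $\alpha=1$, then neither row is constant, so $E\ge4b$. Equality
holds exactly when $\Delta=1$ and each row changes sign once. There are two
such configurations. In the first, both rows are $+$ to the left of the middle
site and $-$ to the right of it, and $(\xi_0,\xi_1)=(+,-)$ at the middle site.
The second is its mirror image. This proves (H2). Both cases now follow from
Theorem \ref{general}.

Finally let $d=b=2$ and $q=1$. The $n$-fold iterate is a kernel of the form
\eqref{f} on blocks of side $2^n$, and its $f$ is nondecreasing and reflection
invariant. We compute its $g$. Suppose that the four spins in a block are
independent, with mean $m_1$ on the left and $m_2$ on the right. The sign of
the sum of four spins is
$\frac38\sum_i\s_i-\frac18\sum_{i<j<l}\s_i\s_j\s_l$. So the block spin has mean
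\[
\psi(m_1,m_2)=\tfrac14(m_1+m_2)(3-m_1m_2).
\]
Starting from $\xi$, the spins at every stage are independent, with means that
do not depend on the height. Thus $g$ is obtained by composing $\psi$ along a
binary tree. The derivative $\partial\psi/\partial m_1=(3-2m_1m_2-m_2^2)/4$ is
positive on $[-1,1]^2$ except at two corners. So $\psi$ is strictly increasing
in each variable, and hence so is $g$. Theorem \ref{soft} applies.
\end{proof}

The last statement gives the temperature range claimed in the introduction.
Fix a large ratio $r=\gamma/\epsilon$ in \eqref{ham}, so that $\gamma$ is
proportional to the inverse temperature. The critical point is at
$\gamma=(\frac12+o(1))\log r$ as $r\to\infty$. The conditions \eqref{region}
hold for all $\gamma$ between $\frac14\log r$ and $\delta r$.

\section{Location of the critical point}
\label{critical}

For the model \eqref{ham}, the exact solution gives
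$\tanh\epsilon_c(\gamma)=e^{-2\gamma}$ \cite{onsager,mw}. For the other models
we need only the order of magnitude of $\epsilon_c(\gamma)$. This follows from
a well known argument of Glimm and Jaffe \cite{gj}, which we include for
completeness. Set $\Phi=0$, and let $\chi=\sum_x\langle\s_0\s_x\rangle$ be the
susceptibility in the infinite volume state with free boundary conditions. Let
$\bar a=a_1+\dots+a_d$.

\begin{proposition}
For $\gamma\ge1$ there is an $\epsilon_c(\gamma)$ such that $\chi<\infty$ for
$0\le\epsilon<\epsilon_c(\gamma)$, and $\chi\to\infty$ as $\epsilon$ increases
to $\epsilon_c(\gamma)$. It satisfies
\[
\frac{e^{-2\gamma}}{2\bar a}\le\epsilon_c(\gamma)\le2e^{-2\gamma}.
\]
\end{proposition}

\begin{proof}
In a finite box $\Lambda$ with free boundary conditions, let
$\chi_\Lambda=\max_x\sum_y\langle\s_x\s_y\rangle$. The Lebowitz inequality
\cite{leb} states that
\[
\langle\s_x\s_y\s_z\s_{z'}\rangle
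-\langle\s_x\s_y\rangle\langle\s_z\s_{z'}\rangle
\le\langle\s_x\s_z\rangle\langle\s_y\s_{z'}\rangle
+\langle\s_x\s_{z'}\rangle\langle\s_y\s_z\rangle .
\]
We sum this over $y$ and over the weak bonds $\{z,z'\}$, with weights $a_i$.
Together with the Griffiths inequalities this gives
$0\le d\chi_\Lambda/d\epsilon\le2\bar a\chi_\Lambda^2$ for almost every
$\epsilon$. By the Griffiths inequalities again, $\chi_\Lambda$ increases to
$\chi$ with $\Lambda$. So $1/\chi$ is a nonincreasing function of $\epsilon$
with Lipschitz constant $2\bar a$. At $\epsilon=0$ the chains are independent
and $\chi=e^{2\gamma}$. Let $\epsilon_c(\gamma)$ be the first zero of
$1/\chi$. The lower bound follows.

For the upper bound, note that the sites $q\Z e_1+\Z e_2$ carry a copy of the
model \eqref{ham}. That model has long range order when
$\tanh\epsilon>e^{-2\gamma}$ \cite{mw}, and the other couplings only increase
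its correlations. So $\tanh\epsilon_c(\gamma)\le e^{-2\gamma}$, which implies
the upper bound.
\end{proof}

Thus \eqref{nbhd} implies \eqref{window} with $\kappa=4\bar a$, and it implies
\eqref{region} once $\gamma_0$ is large.

\end{document}
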